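# Mahler's question for interval exchanges in genus two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minsky and Weiss asked whether almost every point of a non-degenerate analytic curve of interval exchange transformations is uniquely ergodic. We prove that this is so for every permutation of genus two, and hence for all exchanges of at most five intervals. No positivity is required of the tangent vector, and the curve may be Legendrian.

**Keywords:** interval exchanges, unique ergodicity, quantitative non-divergence.

## 1. Introduction

The purpose of this paper is to study unique ergodicity for an interval exchange whose lengths are chosen at random on a submanifold.

Let $\pi$ be an irreducible permutation of $\{1,\dots,d\}$. Let $\Omega$ be the antisymmetric matrix such that, for $i<j$, $\Omega_{ij}=1$ if $\pi(i)>\pi(j)$ and $\Omega_{ij}=0$ otherwise. For $\lambda\in\mathbb R^d_+$, the exchange $T_\lambda$ cuts $[0,\sum\lambda_i)$ into intervals of lengths $\lambda_i$ and translates the $i$-th one by $(\Omega\lambda)_i$. The *genus* of $\pi$ is half the rank of $\Omega$.

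A *connection* is an orbit segment from a cutting point of $T_\lambda^{-1}$ to a cutting point of $T_\lambda$. By Keane [6], there is none if the $\lambda_i$ are rationally independent, and an exchange without connection is minimal. We call $T_\lambda$ *exceptional* if it has no connection and is not uniquely ergodic.

### 1.1 Main results

Masur [10] and Veech [18] showed that exceptional exchanges form a null set. In genus at least two this set is large, since its Hausdorff codimension is $1/2$ [1]. By analogy with the theorem of Kleinbock and Margulis [9] on extremal manifolds, Minsky and Weiss [14, §§1.3 and 6] (see also [19]) asked whether it meets every non-degenerate analytic curve in a null set. This is *Mahler's question for interval exchanges*.

**Theorem 1.1 (Mahler's question in genus two).** *Suppose that $\pi$ has genus at most two. Let $M\subset\mathbb R^d_+$ be a connected analytic submanifold contained in no linear hyperplane. Then $T_\lambda$ is uniquely ergodic for almost every $\lambda\in M$.*

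In genus one there is no exceptional exchange. In genus two, the theorem follows from Keane's result and a more precise criterion.

**Theorem 1.2 (Criterion for unique ergodicity).** *Suppose that $\pi$ has genus two. Let $M\subset\mathbb R^d_+$ be a connected analytic submanifold contained in no subspace isotropic for $\Omega$. Then almost no point of $M$ is exceptional.*

The hypothesis on isotropic subspaces cannot be removed (§5).

Kerckhoff, Masur and Smillie [7] treated the lines which come from varying the direction on a translation surface. Minsky and Weiss [14] treated curves whose tangent vector pairs with the same strict sign against all invariant measures. This includes the curve $(s,s^2,\dots,s^d)$ for $\pi(i)=d+1-i$. Their results hold in every genus, but their condition forces $\langle\lambda,\Omega\dot\lambda\rangle\neq0$. It therefore fails everywhere on a *Legendrian* curve, that is, one along which this quantity vanishes. Such curves can be non-degenerate, and Theorem 1.1 includes them.

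### 1.2 The plane of invariant measures

Assume that the genus is two. The exchange $T_\lambda$ has a class $x$ in the symplectic space $H=H^1(S,\mathbb R)\simeq\mathbb R^4$, where $S$ is its suspension surface. When $T_\lambda$ is exceptional, the classes of its invariant measures span a Lagrangian plane $\mathcal M\ni x$. Along a curve $\lambda(s)$, we write $T_s$, $x(s)$ and $\mathcal M(s)$.

The first step is to show that the curve must be tangent to this plane.

**Theorem 1.3 (Tangency).** *Let $\lambda(s)$ be a $C^1$ curve. For almost every $s$ such that $T_s$ is exceptional, $\dot x(s)\in\mathcal M(s)$.*

The plane $\mathcal M(s)$, which a priori is only measurable in $s$, is then spanned by $x(s)$ and $\dot x(s)$. We are left with a problem about an analytic curve in the variety of Lagrangian planes, which we solve in the space of lattices.

**Theorem 1.4 (Legendrian curves).** *Let $\lambda(s)$ be an analytic curve contained in no isotropic subspace, such that $x(s)$ and $\dot x(s)$ span a Lagrangian plane $\mathcal L(s)$ for every $s$. The set of $s$ for which $T_s$ is exceptional and $\mathcal M(s)=\mathcal L(s)$ has measure zero.*

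The proof of Theorem 1.3 uses an induction at density points, in the manner of [7], and an adaptation to subsurfaces of the covering argument of Minsky and Weiss [13]. It must take into account invariant measures that are singular with respect to Lebesgue measure. For Theorem 1.4 we use the non-divergence theorem of [9] and the linearization method of Dani and Margulis [2].

## 2. Flat surfaces

*From now on $\pi$ has genus two. This section collects the classical facts that we need. The letter $C$ denotes constants which may change from line to line, and $N_0$ is a bound depending only on $d$.*

### 2.1 Suspensions and invariant measures

Masur's polygon, with sides $(\lambda_j,\pi(j)-j)$, defines a translation surface $q(\lambda)$. It lives on a closed surface $S$ of genus two with a finite set $\Sigma$ of marked points. Its vertical flow has $T_\lambda$ as a first return map, and connections correspond to vertical saddle connections.

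Locally in $\lambda$, we fix a geodesic triangulation. The flat structure is then given by two closed forms $dx_\lambda$ and $dy$, constant on each triangle, with $dx_\lambda$ linear in $\lambda$. The class $x$ is that of $dx_\lambda$, and the intersection form $\omega$ on $H$ pulls back to $\pm\Omega$. We identify homology and cohomology by duality, and put
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad h_\tau=\begin{pmatrix}1&\tau\\0&1\end{pmatrix}.$$

Suppose that there is no connection. An invariant probability $m$ of the vertical flow is locally the product of $dy$ and a transverse measure $dx_m$, which has a class $[m]\in H$. The pair $(dx_m,dy)$ is a translation surface $q_m$ of area one, with the same two foliations. We use the following theorems.

* **Katok [5].** The map $m\mapsto[m]$ is injective on invariant measures, and its image is isotropic.
* **Masur [11].** If the vertical flow of $q$ is minimal and not uniquely ergodic, the Riemann surface underlying $g_tq$ leaves every compact subset of moduli space as $t\to+\infty$.

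An exceptional exchange thus has exactly two ergodic probabilities $\mu,\nu$, and $\mathcal M=\langle[\mu],[\nu]\rangle$ is Lagrangian. The exceptional parameters form a Borel set, on which we label $\mu$ and $\nu$ measurably.

Along a curve, the *drift* of $m$ is
$$c(m)=\omega([m],\dot x(s)).$$
It is the $m$-mean of the form $d\dot x=dx_{\dot\lambda}$ evaluated on the unit vertical vector. It is also a non-zero multiple of the mean of the step function $\Omega\dot\lambda$ for the corresponding $T_s$-invariant measure.

### 2.2 Curves and thick parts

A *curve* on a translation surface is an isotopy class of homotopically non-trivial simple closed curves in $S\setminus\Sigma$. Its length is the infimum of the lengths of its representatives. The length is zero exactly when the curve surrounds a single point of $\Sigma$. For the following facts, see [12] and [15].

**(G1)** A curve of positive length has a geodesic representative made of saddle connections. It is unique, except that the curve may be the core of a flat cylinder. It minimizes $\int|dx|$, and remains geodesic under $\mathrm{SL}_2(\mathbb R)$. The geodesics of disjoint curves do not cross.

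**(G2)** A disc or annulus without marked points, which contains no closed geodesic and has boundary length $\ell$, has area at most $C\ell^2$.

**(G3)** Let $D$ be the distance to $\Sigma$. The set $\{D<r\}$ has area at most $Cr^2$ and boundary length at most $Cr$. Its complement has at most $N_0$ components. The level sets of $D$ move by isotopy, except at no more than $N_0$ critical values, which are read off the Delaunay triangulation. Finally, if the injectivity radius at $p$ is $r<D(p)$, then $p$ lies on a closed geodesic of length $2r$ inside a cylinder.

### 2.3 Limits

Let $X_n$ be translation surfaces in a fixed stratum, of arbitrary areas. Let $p_n\in X_n\setminus\Sigma$ be centres of embedded Euclidean discs of a fixed radius.

After extraction, $(X_n,p_n)$ converges to a connected complete translation surface $Z$, with a finite set $P$ of marked points, each a limit of points of $\Sigma$. Convergence means that every compact subset of $Z\setminus P$ embeds in $X_n\setminus\Sigma$ for large $n$, by maps whose derivatives tend to the identity. We identify such a compact set with its images. The surface $Z$ is given by a meromorphic differential on a closed surface, with the poles removed. See [3, §4] and [15]. (If $p_n$ recedes from $\Sigma$, the limit is a plane or a cylinder.)

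On $Z$, the closure of a recurrent, non-closed vertical leaf is a compact domain, called a *minimal component*. Its boundary, if non-empty, consists of vertical saddle connections [17, §11].

## 3. The tangency theorem

*In this section $\lambda(s)$ is a $C^1$ curve, defined near a small compact interval $I$, and $q(s)=q(\lambda(s))$.*

If both ergodic measures have zero drift, then $\dot x(s)\in\mathcal M(s)^\perp=\mathcal M(s)$. So suppose, for a contradiction, that $T_s$ is exceptional and $c(\nu_s)\ne0$ for all $s$ in a set $E\subset I$ of positive measure. By Egorov's theorem we may assume the following, uniformly for $s\in E$.

* **(E1)** The classes $[\mu_s]$ and $[\nu_s]$ are bounded, and $[\mu_s]\wedge[\nu_s]$ is bounded away from zero.
* **(E2)** For $m=\mu_s,\nu_s$, the average of $d\dot x$ over the vertical segment of length $L$ issuing from a point tends to $c(m)$ in $L^1(m)$ as $L\to\infty$.
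* **(E3)** The surface $g_tq(s)$ leaves every compact set as $t\to\infty$.

### 3.1 Twisted limits

We consider sequences of pointed surfaces
$$X_n=\varrho_n^{-1}g_{t_n}q(s_n),\qquad s_n\in E,\quad t_n\to\infty,\quad N_n:=e^{t_n}\varrho_n\to\infty,$$
converging to some $(Z,P)$. The factor $\varrho_n>0$ allows us to look at parts of the surface of very small area. A unit vertical segment of $X_n$ has length $N_n$ in $q(s_n)$.

The sequence is *admissible* if, for some $\kappa\in(0,1)$,
$$\inf_{0<\delta\le\kappa e^{-2t_n}}\frac{|E\cap[s_n-\delta,s_n+\delta]|}{2\delta}\longrightarrow1.\tag{3.1}$$

*Remark.* Let $\delta_n\le\kappa e^{-2t_n}/2$. By the Hardy–Littlewood maximal inequality, a proportion $1-o(1)$ of the points of $[s_n-\delta_n,s_n+\delta_n]$ lie in $E$ and satisfy (3.1) for the radii $\delta\le\delta_n$. This is how we preserve admissibility when we move $s_n$.

For $|\tau|\le\kappa$, let
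$$X_n^\tau=\varrho_n^{-1}g_{t_n}q(s_n+\tau e^{-2t_n}),$$
and denote its forms by $(dx^\tau,dy)$. Put $dv_n=\varrho_n^{-1}e^{-t_n}d\dot x(s_n)$. In the metric of $X_n$, uniformly,
$$dx^{\tau'}-dx^\tau=(\tau'-\tau)\big(dv_n+o(1)\big),\qquad|dv_n|\le C,\tag{3.2}$$
and the horizontal coefficient of $dv_n$ is $O(e^{-2t_n})$.

The local primitives of $dv_n$ are uniformly Lipschitz. After extraction they converge locally uniformly on $Z\setminus P$, and define a closed form
$$dv=\rho\,dy.$$
As this form is closed, the bounded function $\rho$ locally depends only on $y$.

**Definition.** The limit of an admissible sequence is *twisted* if $\rho$ equals a non-zero constant on an open subset of $Z\setminus P$ which carries two cycles with non-zero intersection number. It is a *twisted piece* if $Z$ is compact and $\rho$ is a non-zero constant on all of $Z$.

We shall construct a twisted limit, turn it into a twisted piece, and show that a twisted piece can always be enlarged. The last assertion is absurd, because the topology of $S\setminus\Sigma$ is fixed.

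### 3.2 Existence of a twisted limit

**Proposition 3.1 (Existence).** *There is a twisted limit.*

The proof rests on the scarcity of long repetitions with non-zero drift. For a word $u$ in the letters $1,\dots,d$, let $\delta_u(s)$ be the sum of the $(\Omega\lambda(s))_i$ over its letters. For $c>0$, let $B_c(N,K)$ be the set of $s\in I$ such that some itinerary of $T_s$ contains a power $u^k$ with
$$|u|\le N,\qquad k|u|\ge KN,\qquad|\dot\delta_u(s)|\ge c|u|.$$

**Lemma 3.2 (Repetitions).** *We have $|B_c(N,K)|\le C/K$, where $C$ is independent of $N$ and $K$.*

*Proof.* We may take $K$ large. Subdividing $I$, we may assume that every word concerned satisfies $|\dot\delta_u|\ge c|u|/2$ on a fixed neighbourhood $I'$ of $I$. We may also take $u$ primitive and, at the cost of one repetition, keep a single word in each cyclic class.

Let $w_u(s)$ be the length of the interval of points whose itinerary begins with $u$. This function is $C|u|$-Lipschitz, and $u^k$ occurs if and only if $(k-1)|\delta_u(s)|<w_u(s)$.

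If this holds at $s\in I$ with $k$ large, then $\delta_u$ has a unique zero $s_u\in I'$, and $|s-s_u|\le Cw_u(s)/(k|u|)$. In particular $w_u(s)\le2w_u(s_u)$. On the other hand, $u^5$ occurs as soon as $|s-s_u|\le w_u(s_u)/(C|u|)$. Hence
$$|\{s\in I:u^k\text{ occurs}\}|\le\frac Ck\,|\{s\in I':u^5\text{ occurs}\}|.$$

Fix $s$ and an integer $n$. Each class with $n\le|u|<2n$ for which $u^5$ occurs supplies at least $n$ factors of length $4n$. By the Fine–Wilf theorem [4], different classes supply different factors. As $T_s$ has at most $4dn$ factors of that length, there are at most $4d$ such classes.

These lengths therefore contribute at most $Cn/(KN)$. It remains to sum over the powers of two $n\le N$. ∎

*Proof of Proposition 3.1.* Fix $c>0$. By the lemma, we can choose numbers $K_1,K_2,\dots$ so that $\bigcup_jB_c(jN,K_j)$ has arbitrarily small measure, uniformly in $N$. By Fatou's lemma, for almost every $s$ there are numbers $K_j$ and a sequence $N_n\to\infty$ such that
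$$s\notin B_c(jN_n,K_j)\qquad\text{for all }j\text{ and }n.\tag{3.3}$$
Choose a density point $s\in E$ with this property, for a rational $c$ smaller than the absolute value of the $\nu_s$-mean of $\Omega\dot\lambda(s)$. Write $\nu=\nu_s$, and consider the surfaces $Q_n=g_{\log N_n}q_\nu$.

We claim that no subsequence of $Q_n$ contains cylinders with area bounded below, whose cores have bounded length and horizontal holonomy tending to zero.

Indeed, a vertical leaf of $q_\nu$ would cross such a cylinder in a time $L_n$ with $L_n/N_n\to\infty$. Apart from boundedly many letters, its itinerary would be a power of a word $u_n$ of length $O(N_n)$. The cylinder has $\nu$-measure bounded below, so by the ergodic theorem $\dot\delta_{u_n}(s)/|u_n|$ would tend to the mean of $\Omega\dot\lambda(s)$. This contradicts (3.3).

By (G3) and the claim, a subsequence of $Q_n$ has points with injectivity radius and distance to $\Sigma$ bounded below. We obtain a limit of finite area. By the claim again it has no vertical cylinder, so it has a minimal component.

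Let $A,A'$ be compact horizontal segments in this component which meet no vertical saddle connection. Every point of $A$ has a dense forward or backward leaf. By compactness, $A$ is covered by finitely many intervals which flow into $A'$. This persists in $Q_n$. Hence the images of $A$ and $A'$ have comparable mass, uniformly in $n$, for *every* transverse invariant measure, and in particular for $dx_{\lambda(s)}$.

Let $w_n$ be the $dx_{\lambda(s)}$-length of the image of $A$, and put
$$s_n=s,\qquad e^{2t_n}=N_n/w_n,\qquad\varrho_n=\sqrt{N_nw_n}.$$
This sequence satisfies (3.1).

The return map to $A$ is not the identity. So two return trajectories, closed up along $A$, have non-zero intersection number. Cover these two cycles by finitely many overlapping rectangles which avoid the vertical saddle connections. By the preceding paragraph, these rectangles and their overlaps have sides bounded above and below in $X_n$.

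After extraction they converge to rectangles in a limit $Z$ of $X_n$, whose union carries the two cycles. Each rectangle has $\nu$-measure bounded below, so (E2) gives $\rho=c(\nu)\neq0$ on it. ∎

### 3.3 From a twisted limit to a twisted piece

It is here that we use that $\mathcal M(s)$ is Lagrangian.

**Proposition 3.3 (Closing).** *Suppose that $X_n$ has a twisted limit $(Z,P)$. Then $Z$ is compact. Moreover, after extraction, there are $\tau_n$ such that $X_n^{\tau_n}$ is admissible and converges to a twisted piece homeomorphic to $(Z,P)$.*

*Proof.* Let $U$ be an open set on which $\rho=c\ne0$, and let $e_1,e_2$ be cycles in $U$ with non-zero intersection number.

If $\tau_n\to\tau$, then by (3.2) the surfaces $X_n^{\tau_n}$ converge to $Z^\tau=(Z,dx+\tau\,dv,dy)$. A vertical saddle connection $\sigma$ of $Z^\tau$ satisfies $x(\sigma)+\tau v(\sigma)=0$. There are only countably many homotopy classes of paths with ends in $P$. We can therefore choose $|\tau|<\kappa/2$ such that
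$$v(\sigma)=0\quad\text{for every vertical saddle connection }\sigma\text{ of }Z^\tau.\tag{3.4}$$
By the remark in §3.1, we may choose $\tau_n\to\tau$ so that the new sequence is admissible. Let $\mu_n,\nu_n$ be the ergodic probabilities at the new parameters, and $\mathcal M_n$ the span of their classes.

Let $U'\subset U$ be a compact neighbourhood of the two cycles. We claim that $\mu_n(U')+\nu_n(U')$ is bounded below.

The class of $e_i$ in $H$ has norm $O(N_n)$. Covering $e_i$ by rectangles gives $|[m](e_i)|\le Cm(U')/N_n$ for $m=\mu_n,\nu_n$. If both masses tended to zero along a subsequence, then by (E1) each $e_i$ would lie at distance $o(1/N_n)$ from $\mathcal M_n^\perp=\mathcal M_n$. Since $\mathcal M_n$ is isotropic, the non-zero integer $\omega(e_1,e_2)$ would tend to zero. This proves the claim.

After extraction, one of the two sequences of measures converges on $Z^\tau\setminus P$ to a finite measure $m$ with $m(U)>0$. It is invariant along vertical leaves. By (E2), $dv$ is a fixed multiple of $dy$ along every vertical segment in the support of $m$. Since this support meets $U$, the multiple is $c$.

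It follows from (3.4) that the support contains no vertical saddle connection. Nor does it contain a closed leaf. Otherwise, as $\rho$ is constant in the horizontal direction, we would have $\rho=c$ on the whole cylinder of that leaf, and its boundary would violate (3.4).

Infinite separatrices have measure zero, because $m$ is finite. The vertical flow is thus defined for all time $m$-almost everywhere. By Poincaré recurrence, the support of $m$ contains a minimal component, which by (3.4) has no boundary. Therefore $Z$ is compact, $m$ has full support, and $\rho=c$ everywhere. ∎

### 3.4 Non-divergence in a subsurface

Let $(Z,P)$ be a twisted piece, with $\rho=c$. Let $Z_r$ be the complement of the open discs of radius $r$ about $P$, and fix $R$ such that the discs of radius $2R$ are embedded and disjoint.

The image $Y_n$ of $Z_R$ is an essential subsurface of $S\setminus\Sigma$. It has genus at least one, and the lengths of its boundary curves tend to zero. The *complexity* of the piece is $3\,\mathrm{genus}(Z)+|P|$; it is at most $N_0$.

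**Proposition 3.4 (Enlargement).** *Given a twisted piece, there is a twisted piece of strictly greater complexity.*

Write $|\gamma|$ for the length of a curve in $X_n$, and $\ell_{\tau,b}(\gamma)$ for its length in $g_bX_n^\tau$. Call $\gamma$ *interior* if it lies in $Y_n$ and is not isotopic to a boundary curve. Interior curves have $|\gamma|$ bounded below. We decrease $\kappa$ so that $2|c|\kappa\le1$.

Consider any flat structure that is $C$-bi-Lipschitz to $X_n$. Replace each boundary curve of $Y_n$ by its geodesic, or by a point if its length is zero. When the curve is the core of a cylinder, take the side of the cylinder facing $Y_n$. These geodesics meet $\Sigma$ and have length $o(1)$.

They bound a region, the *core* of $Y_n$, made of $Z_R$ and one annulus for each point of $P$. By (G2), the area of the core is bounded above and below. By (G1), it contains the geodesics of the interior curves.

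**Lemma 3.5 (Lengths along the curve).** *There is $c_1>0$ such that, for large $n$, all $b\ge0$ and all $|\tau|,|\tau'|\le\kappa$,*
$$\ell_{\tau',b}(\gamma)\le\ell_{\tau,b}(\gamma)+Ce^b|\tau'-\tau|\,|\gamma|\qquad\text{for every curve }\gamma,\tag{3.5}$$
$$\ell_{\tau,b}(\gamma)+\ell_{\tau',b}(\gamma)\ge c_1e^b|\tau'-\tau|\,|\gamma|\qquad\text{for every interior curve }\gamma.\tag{3.6}$$

*Proof.* For (3.5), apply (3.2) along the geodesic of $\gamma$ in $X_n^\tau$.

For (3.6), put $\delta=\tau'-\tau$, and let $\phi(X)$ be the horizontal length $\int|dx|$ of the geodesic of $\gamma$ in $X$. Since $\ell_{\tau,b}(\gamma)\ge e^b\phi(X_n^\tau)$, it suffices to bound $\phi(X_n^\tau)+\phi(X_n^{\tau'})$ from below.

The geodesic is the same in $X_n^\tau$ and in $h_{c\delta}X_n^\tau$, and
$$|x|+|x+c\delta y|\ge\tfrac12|c\delta|\,(|x|+|y|).$$
Hence, for a constant $c_1>0$,
$$\phi(X_n^\tau)+\phi(h_{c\delta}X_n^\tau)\ge2c_1|\delta||\gamma|.$$
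It remains to show that $|\phi(X_n^{\tau'})-\phi(h_{c\delta}X_n^\tau)|\le c_1|\delta||\gamma|$.

Let $\eta=dx^{\tau'}-dx^\tau-c\delta\,dy$. By (3.2), $|\eta|\le C|\delta|$. Moreover, for each fixed $r$, the integral of $\eta$ over an arc of bounded length in $Z_r$ is $o(|\delta|)$, uniformly.

Join the two surfaces by the flat structures
$$X(\zeta)=(dx^\tau+c\delta\,dy+\zeta\eta,\ dy),\qquad0\le\zeta\le1,$$
all $C$-bi-Lipschitz to $X_n$. Let $\sigma_j$ be the saddle connections of the geodesic of $\gamma$ in $X(\zeta)$. They persist for $\zeta'$ near $\zeta$, so
$$\phi(X(\zeta'))\le\phi(X(\zeta))+|\zeta'-\zeta|\sum_j|\eta(\sigma_j)|.$$
It is therefore enough to prove that $\sum_j|\eta(\sigma_j)|\le c_1|\delta||\gamma|$ for every $\zeta$.

Fix $r<R/2$. A *visit* is a component of the geodesic outside $Z_R$ which leaves $Z_r$. A visit has length at least $R/C$, so there are at most $C|\gamma|/R$ visits.

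Each visit is a limit of simple arcs in an annulus of the core, with both ends on the outer circle. It is thus homotopic to an arc of that circle, and has length at most $CR$. Its *middle part* is the portion between its first exit from $Z_r$ and its last return.

The two remaining portions have bounded length and lie in $Z_r$. So they wind around the annulus a number of times bounded in terms of $r$, and the same then holds for the middle part. Compare the middle part with a homotopic path that goes in to a much smaller fixed circle, winds there, and comes back. For large $n$, this shows that its length is at most $Cr$.

The middle parts thus have total length at most $Cr|\gamma|/R$. The rest of the geodesic lies in $Z_r$, meets no marked point, and can be cut into $C|\gamma|/R$ arcs of bounded length. Consequently
$$\sum_j|\eta(\sigma_j)|\le\big(Cr/R+o(1)\big)|\delta||\gamma|.$$
We conclude by taking $r$ small and then $n$ large. ∎

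*Proof of Proposition 3.4.* If every boundary curve of $Y_n$ surrounded a single marked point, $X_n$ would converge to $Z$ within the stratum, contrary to (E3). So we may assume that the total length $|\partial Y_n|$ is positive.

Fix a large constant $\Lambda$, and then a small constant $\varepsilon$. Since $X_n$ has no vertical saddle connection, there is $b_n\to\infty$ such that $\ell_{0,b_n}(\partial Y_n)=\varepsilon$. Let $J_n=[-\delta_n,\delta_n]$, where
$$\delta_n=\min\Big(\frac\kappa2,\ \frac{\varepsilon}{2Ce^{b_n}|\partial Y_n|}\Big).$$
Then $e^{b_n}\delta_n\to\infty$, and by (3.5),
$$\varepsilon/2\le\ell_{\tau,b_n}(\partial Y_n)\le2\varepsilon\qquad\text{for all }\tau\in J_n.\tag{3.7}$$

*Step 1: most parameters have no isolated interior curve.* Put $r_j=4\varepsilon\Lambda^j$ for $0\le j\le2N_0+1$. Say that an interior curve $\gamma$ is *$j$-isolated at $\tau$* if

* $\ell_{\tau,b_n}(\gamma)\le Cr_j$, with $C$ as in (G3), and
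* every curve $\gamma'$ which intersects $\gamma$ essentially satisfies $\ell_{\tau,b_n}(\gamma')\ge(\Lambda-1)r_j$.

Fix $j$. For each $\gamma$ that is $j$-isolated somewhere in $J_n$, choose such a parameter $\tau_\gamma$. Let $B_\gamma$ be the interval centred at $\tau_\gamma$ of radius
$$\frac{\Lambda r_j}{10Ce^{b_n}|\gamma|},$$
with $C$ as in (3.5). This radius is $O(e^{-b_n})$, so $B_\gamma\subset2J_n$ for large $n$.

Suppose that $B_\gamma$ meets $B_{\gamma'}$, with $|\gamma'|\le|\gamma|$. By (3.5),
$$\ell_{\tau_\gamma,b_n}(\gamma')\le Cr_j+\Lambda r_j/5<(\Lambda-1)r_j,$$
so $\gamma$ and $\gamma'$ are disjoint. The intervals $B_\gamma$ therefore have multiplicity at most $N_0$.

By (3.6), the set of parameters at which $\gamma$ is $j$-isolated has diameter at most $C|B_\gamma|/\Lambda$. Summing over $\gamma$ and $j$, we find that if $\Lambda$ is large enough, then on at least half of $J_n$ no interior curve is $j$-isolated for any $j$.

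By the remark in §3.1, we can choose $\tau_n$ in this half so that $X_n'=g_{b_n}X_n^{\tau_n}$ has its parameter in $E$ and satisfies (3.1).

*Step 2: the subsurface is thick in $X'_n$.* By (G3), after extraction there is a fixed $r=r_j$ such that the function $D$ on $X_n'$ has no critical value in $[r,\Lambda r]$. Every boundary curve of $\{D\ge r\}$ then has length at most $Cr$ and a collar of width $(\Lambda-1)r$. By Step 1, none of these curves is interior.

By (3.7), the boundary of the core lies in $\{D\le r/2\}$. So each component of $\{D\ge r\}$ lies either inside or outside the core. The area of the core is bounded below independently of $\varepsilon$, because $g_{b_n}$ preserves areas. If $\varepsilon$ is small, some component $Y_n'$ inside the core therefore has area bounded below independently of $\varepsilon$.

By (G2), $Y'_n$ is neither a disc nor an annulus parallel to the boundary. Since none of its boundary curves is interior, it is isotopic to $Y_n$.

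No closed geodesic of length less than $r$ meets $Y_n'$. Otherwise the boundary of its cylinder would lie in $\{D<r\}$, and $Y_n'$, which has positive genus, would be contained in the cylinder. The injectivity radius is thus bounded below on $Y_n'$.

As the core has bounded area, $Y'_n$ is covered by boundedly many Euclidean discs of fixed radius. After extraction, it converges to a compact subset of $Z'\setminus P'$, where $(Z',P')$ is a limit of $X_n'$. A small neighbourhood $U$ of this subset carries two cycles with non-zero intersection number, and its images lie in the core.

*Step 3: the new limit is twisted.* Let $dv'_n$ be the form $dv_n$ computed at the parameter of $X_n^{\tau_n}$. In $X_n^{\tau_n}$, the average of $dv_n'$ over the unit vertical segment issuing from a point tends to $c$ in $L^1$ of the core. Indeed, it is bounded, and it converges uniformly for segments contained in any fixed $Z_{r'}$, while the other segments issue from a part of the core of area $O(r')$.

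A rectangle of $U$ corresponds to a rectangle in the core of $X_n^{\tau_n}$, with area bounded below and height tending to infinity. Averaging over it shows that $\rho=c$ on $U$. So $Z'$ is twisted.

By Proposition 3.3, $Z'$ is compact, and there is a twisted piece homeomorphic to $(Z',P')$. The subsurface of $S\setminus\Sigma$ defined by $Z'$ contains $Y_n'$, and its boundary curves have lengths tending to zero in $X_n'$. By (3.7), some boundary curve of $Y_n'$ is isotopic to none of them. The complexity has therefore strictly increased. ∎

*Proof of Theorem 1.3.* Propositions 3.1 and 3.3 give a twisted piece. Proposition 3.4 then gives twisted pieces of arbitrarily large complexity, which is impossible. ∎

## 4. Legendrian curves and the space of lattices

*In this section $\lambda(s)$ is as in Theorem 1.4. We identify $H^1(S,\mathbb Z)\subset H$ with the standard symplectic lattice $\mathbb Z^4\subset\mathbb R^4$.*

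Write $\mathbb R^4=\mathcal L^+\oplus\mathcal L^-$ as a sum of two Lagrangian coordinate planes, and let $a_t$ act by $e^{\pm t}$ on $\mathcal L^\pm$. On a small interval, choose an analytic map $s\mapsto k(s)\in\mathrm{Sp}_4(\mathbb R)$ with $k(s)\mathcal L(s)=\mathcal L^-$. We associate to the parameter $s$ the lattices
$$\Delta_{s,t}=a_tk(s)\mathbb Z^4.$$

Let $E$ now be the set of $s$ such that $T_s$ is exceptional and $\mathcal M(s)=\mathcal L(s)$. For $s\in E$, the vectors $k(s)[\mu_s]$ and $k(s)[\nu_s]$ form a basis of $\mathcal L^-$. Let $\mu^*,\nu^*$ be the dual basis of $\mathcal L^+$, and put
$$\mathbf w_0(s)=k(s)[\mu_s]\wedge\mu^*\in\wedge^2\mathbb R^4.$$

### 4.1 A correspondence

**Proposition 4.1 (Exceptional exchanges and split lattices).** *Let $s\in E$ and let $K$ be a compact set of lattices. If $t_n\to\infty$ and $\Delta_{s,t_n}\in K$, then the distance from $\mathbf w_0(s)$ to $\wedge^2\Delta_{s,t_n}$ tends to zero.*

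*Proof.* It suffices to prove this along a subsequence. Put $m=(\mu_s+\nu_s)/2$. There is a vertically invariant set $A$ such that
$$dx_{\mu_s}=2\cdot\mathbf 1_A\,dx_m,\qquad dx_{\nu_s}=2\cdot\mathbf 1_{A^c}\,dx_m.$$

Let $\|\cdot\|_t$ be the Hodge norm of $g_tq_m$, that is, the least $L^2$-norm of a closed representative. Every class satisfies $\|\xi\|_t\le e^t\|\xi\|_0$, and the representatives above give $\|[\mu_s]\|_t,\|[\nu_s]\|_t\le2e^{-t}$. Hence $\|\xi\|_t\le C|a_tk(s)\xi|$. The lattice $\mathbb Z^4$ has covolume one for both Euclidean norms, so the reverse inequality holds as well:
$$C^{-1}|a_tk(s)\xi|\le\|\xi\|_t\le C|a_tk(s)\xi|\qquad(t\ge0).\tag{4.1}$$
Here $C$ depends on $s$.

The Jacobians of the surfaces $g_{t_n}q_m$ therefore stay in a compact set. By Masur's theorem, the Riemann surfaces themselves do not. After extraction, they converge to a singular stable curve of compact type, which in genus two is a union of two elliptic curves $S_1,S_2$.

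The pinched curve splits $H^1(S,\mathbb Z)$ into unimodular symplectic planes $W_{1,n}\oplus W_{2,n}$. The Hodge norms converge to the orthogonal sum of those of $S_1$ and $S_2$.

On $S_j$, the Abelian differentials converge to a holomorphic form $\alpha_j$, possibly zero. If $\alpha_j\neq0$, then after extraction $\mathbf 1_A$ converges in measure on $S_j$ to a constant, equal to $0$ or $1$. Indeed, $\mathbf 1_A$ is vertically invariant. Also, a bounded horizontal translation of $g_{t_n}q_m$ is a translation of $q_m$ by $O(e^{-t_n})$, which changes $\mathbf 1_A$ by $o(1)$ in $L^2$.

On each $S_j$, at least one of the classes $e^{t_n}[\mu_s]$ and $e^{t_n}[\nu_s]$ thus tends to zero. By (4.1), both have norms bounded below. After renumbering, the first is asymptotically contained in $W_{1,n}\otimes\mathbb R$ and the second in $W_{2,n}\otimes\mathbb R$.

Let $\mathbf w_n$ be the positive generator of $\wedge^2W_{1,n}$. By (4.1), after extraction $a_{t_n}k(s)\mathbf w_n$ converges to a vector $\mathbf w$ on which $\omega$ takes the value $1$. It represents a plane which contains $k(s)[\mu_s]$ and is $\omega$-orthogonal to $k(s)[\nu_s]$.

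For every fixed $b\in\mathbb R$, the same curve is pinched along the times $t_n+b$, so $\|\mathbf w_n\|_{t_n+b}\to1$. By (4.1), $a_b\mathbf w$ is bounded for $b\in\mathbb R$. This means that $\mathbf w\in\mathcal L^-\wedge\mathcal L^+$. Together, these properties force $\mathbf w=\mathbf w_0(s)$. ∎

### 4.2 Non-divergence and linearization

The only properties of the curve that we need are the following.

**Lemma 4.2 (Non-degeneracy of the tangent planes).** *On any interval, $\mathcal L(s)$ is not constant, no non-zero vector lies in all the $\mathcal L(s)$, and no symplectic plane meets all the $\mathcal L(s)$ non-trivially.*

*Proof.* The first assertion follows from analyticity, since the curve lies in no isotropic subspace.

We have $\omega(x,\dot x)=\omega(x,\ddot x)=0$. If $\omega(\dot x,\ddot x)$ vanished identically, $\ddot x$ would lie in $\mathcal L$, and $\mathcal L$ would be constant. So $\omega(x,\dddot x)=-\omega(\dot x,\ddot x)$ is non-zero outside a discrete set, and there $x,\dot x,\ddot x,\dddot x$ form a basis. In particular the $x(s)$ span $H$. A vector lying in all the $\mathcal L(s)$ is orthogonal to all the $x(s)$, hence zero.

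Finally, suppose that a symplectic plane $W$ meets every $\mathcal L(s)$. Then $\mathcal L(s)$ is the sum of a line in $W$ and a line in $W^\perp$. The components of $x$ in $W$ and $W^\perp$ are thus proportional to their derivatives. Both have constant direction, and $\mathcal L$ is constant, a contradiction. ∎

A function $f$ is *$(C,\alpha)$-good* on an interval if, for every subinterval $B$ and every $\varepsilon>0$,
$$|\{s\in B:|f(s)|\le\varepsilon\sup\nolimits_B|f|\}|\le C\varepsilon^\alpha|B|.$$
Near any point, the elements of a finite-dimensional space of analytic functions are $(C,\alpha)$-good with uniform constants [8, Proposition 2.1]. So are the norms of vectors whose coordinates lie in such a space.

We use the following form of [9, Theorem 5.2]. Let $F(s)\in\mathrm{SL}_4(\mathbb R)$. Suppose that for every non-zero decomposable integer multivector $\mathbf v$, the function $|F(s)\mathbf v|$ is $(C,\alpha)$-good on $3^4I$ and has supremum at least $c>0$ on $I$. Then the set of $s\in I$ for which $F(s)\mathbb Z^4$ has a non-zero vector shorter than $\varepsilon$ has measure at most $C'\varepsilon^\alpha|I|$, where $C'$ depends only on $C,\alpha,c$.

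*Proof of Theorem 1.4.* Suppose that $|E|>0$. Choose a small interval $I$ about a density point of $E$, so that the goodness property holds on $3^4I$ for the space spanned by the constants and the minors of $k(s)$. By Lusin's theorem, we may replace $E$ by a compact subset of $I$, of positive measure, on which $\mathbf w_0$ is continuous.

The subspace contracted by $a_tk(s)$ is $\mathcal L(s)$ in $\mathbb R^4\simeq\wedge^3\mathbb R^4$, and the line $\wedge^2\mathcal L(s)$ in $\wedge^2\mathbb R^4$. By Lemma 4.2 and compactness, for each interval $J\subset I$ there is $c_J>0$ such that
$$\sup_{s\in J}|a_tk(s)\mathbf v|\ge c_J|\mathbf v|\qquad\text{for all multivectors }\mathbf v\text{ and all }t\ge0.\tag{4.2}$$
By the non-divergence theorem and Mahler's compactness criterion, there is a compact set $K$ of lattices such that $|\{s\in I:\Delta_{s,t}\notin K\}|\le|E|/3$ for all $t\ge0$. Choose $r>0$ such that $\wedge^2\Delta$ has no non-zero vector of length at most $2r$ for $\Delta\in K$.

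Let $0<\varepsilon<r/2$, and put
$$E_t=\{s\in E:\ \Delta_{s,t}\in K,\ \ \mathrm{dist}(\mathbf w_0(s),\wedge^2\Delta_{s,t})<\varepsilon\}.$$
By Proposition 4.1, $|E_t|\ge|E|/2$ for large $t$.

We now bound $|E_t|$ from above. The argument is that of Dani and Margulis [2]; the covering of the bad set by intervals on which a single lattice vector is responsible also appears in de Saxcé [16, §6.3].

Cut $I$ into finitely many intervals $J$ such that, on $J\cap E$, the vector $\mathbf w_0(s)$ stays within $\varepsilon$ of a constant $\mathbf w_J$. For non-zero decomposable $\mathbf w\in\wedge^2\mathbb Z^4$ representing a symplectic plane, put
$$f_{\mathbf w}(s)=|a_tk(s)\mathbf w-\mathbf w_J|.$$
The approximating vectors in the proof of Proposition 4.1 are of this type, so we may restrict to them in the definition of $E_t$. The functions $f_{\mathbf w}$ are uniformly $(C,\alpha)$-good.

We claim that $\sup_Jf_{\mathbf w}>r$ for all such $\mathbf w$, once $t$ is large. By (4.2), only finitely many $\mathbf w$, independently of $t$, can violate this. For each of them, Lemma 4.2 gives a point $s\in J$ at which $\mathcal L(s)$ is transverse to the plane of $\mathbf w$. There $f_{\mathbf w}(s)$ grows like $e^{2t}$, which proves the claim.

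For $s\in E_t\cap J$, choose $\mathbf w$ with $f_{\mathbf w}(s)<2\varepsilon$. Let $B_s$ be the component of $\{f_{\mathbf w}<r\}\cap J$ containing $s$. By the claim, $\sup_{B_s}f_{\mathbf w}=r$.

If $s'\in B_s\cap E_t$, the vector chosen for $s'$ is again $\mathbf w$, by the definition of $r$. Hence $f_{\mathbf w}(s')<2\varepsilon$, and
$$|B_s\cap E_t|\le C(2\varepsilon/r)^\alpha|B_s|.$$
Any compact subset of $E_t\cap J$ is covered by a family of intervals $B_s$ of multiplicity at most two. Summing, we obtain
$$|E|/2\le|E_t|\le2C(2\varepsilon/r)^\alpha|I|.$$
This is absurd for small $\varepsilon$. ∎

### 4.3 Proof of the main results

*Proof of Theorem 1.2.* Work in a chart which identifies an open subset of $M$ with a ball. By analyticity, the ball contains two points with $\langle\lambda,\Omega\lambda'\rangle\neq0$. By analyticity again, almost every line parallel to the segment joining them gives a curve contained in no isotropic subspace. By Fubini's theorem, we may assume that $M$ is such a curve.

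Suppose that its exceptional parameters have positive measure. By Theorem 1.3, both $x(s)$ and $\dot x(s)$ lie in $\mathcal M(s)$ at almost every one of them. The analytic function $\omega(x,\dot x)$ then vanishes on a set of positive measure, hence identically.

The function $x\wedge\dot x$ is not identically zero, since the curve lies in no isotropic subspace. Outside a discrete set, $x$ and $\dot x$ therefore span a Lagrangian plane $\mathcal L(s)$. This plane equals $\mathcal M(s)$ on a set of positive measure, which contradicts Theorem 1.4. ∎

*Proof of Theorem 1.1.* Since $M$ lies in no hyperplane, almost every $\lambda\in M$ has rationally independent coordinates, so $T_\lambda$ has no connection. In genus one, Katok's theorem gives unique ergodicity. In genus two, an isotropic subspace is proper, and Theorem 1.2 applies. ∎

## 5. Some examples

**The moment curve.** For every irreducible permutation of at most five letters, Theorem 1.1 shows that the exchange with lengths $(s,s^2,\dots,s^d)$ is uniquely ergodic for almost every $s>0$. The same holds when these lengths are assigned to the intervals in any order.

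**A Legendrian curve.** Let $d=5$ and $\pi(i)=6-i$. The two-form defined by $\Omega$ is
$$d(\lambda_1+\lambda_2)\wedge d(\lambda_2+\lambda_3+\lambda_4+\lambda_5)+d(\lambda_3+\lambda_4)\wedge d(\lambda_4+\lambda_5).$$
For $0<s<1$, put $p(s)=s+s^2-s^3/9-s^4$ and
$$\lambda(s)=\big(1+p(s),\ 2-p(s),\ s^2-s^4,\ s^4,\ s-s^4\big).$$
The four linear forms above take the values $3$, $2+s^3/9$, $s^2$ and $s$. Hence $\langle\lambda,\Omega\dot\lambda\rangle=s^2-s^2=0$, and the positivity condition of [14] holds nowhere. The five coordinates are linearly independent, so $T_s$ is nevertheless uniquely ergodic for almost every $s$.

**Isotropic segments.** Let $T$ be exceptional. Its invariant probabilities give a segment of length vectors, and all the corresponding exchanges are topologically conjugate to $T$. Every point of this segment is exceptional. The segment lies in an isotropic subspace, so the hypothesis of Theorem 1.2 cannot be omitted.

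## 6. Conclusion

We end with two problems that this paper leaves open.

**Higher genus.** We do not answer Mahler's question in genus $g\ge3$. The invariant measures of an exceptional exchange need then no longer span a Lagrangian subspace. This property is used in Proposition 3.3, and again to recover $\mathcal M(s)$ from the tangent line.

**Smooth curves.** Theorem 1.3 requires only one derivative, and analyticity enters in §4. Does Theorem 1.1 hold for every smooth curve whose derivatives span $\mathbb R^d$ almost everywhere?

## References

1. J. Chaika and H. Masur, *The set of non-uniquely ergodic d-IETs has Hausdorff codimension 1/2*, Invent. Math. 222 (2020).
2. S. G. Dani and G. A. Margulis, *Limit distributions of orbits of unipotent flows and values of quadratic forms*, Adv. Soviet Math. 16 (1993).
3. A. Eskin, M. Kontsevich and A. Zorich, *Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichmüller geodesic flow*, Publ. Math. IHÉS 120 (2014).
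4. N. J. Fine and H. S. Wilf, *Uniqueness theorems for periodic functions*, Proc. Amer. Math. Soc. 16 (1965).
5. A. Katok, *Invariant measures of flows on oriented surfaces*, Soviet Math. Dokl. 14 (1973).
6. M. Keane, *Interval exchange transformations*, Math. Z. 141 (1975).
7. S. Kerckhoff, H. Masur and J. Smillie, *Ergodicity of billiard flows and quadratic differentials*, Ann. of Math. 124 (1986).
8. D. Kleinbock, *An "almost all versus no" dichotomy in homogeneous dynamics and Diophantine approximation*, Geom. Dedicata 149 (2010).
9. D. Kleinbock and G. A. Margulis, *Flows on homogeneous spaces and Diophantine approximation on manifolds*, Ann. of Math. 148 (1998).
10. H. Masur, *Interval exchange transformations and measured foliations*, Ann. of Math. 115 (1982).
11. H. Masur, *Hausdorff dimension of the set of nonergodic foliations of a quadratic differential*, Duke Math. J. 66 (1992).
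12. H. Masur and J. Smillie, *Hausdorff dimension of sets of nonergodic measured foliations*, Ann. of Math. 134 (1991).
13. Y. Minsky and B. Weiss, *Nondivergence of horocyclic flows on moduli space*, J. Reine Angew. Math. 552 (2002).
14. Y. Minsky and B. Weiss, *Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges*, Ann. Sci. Éc. Norm. Supér. 47 (2014); arXiv:1102.4719.
15. K. Rafi, *Thick-thin decomposition for quadratic differentials*, Math. Res. Lett. 14 (2007).
16. N. de Saxcé, *Groupes arithmétiques et approximation diophantienne*, habilitation thesis, Université Sorbonne Paris Nord, 2021.
17. K. Strebel, *Quadratic differentials*, Springer, 1984.
18. W. A. Veech, *Gauss measures for transformations on the space of interval exchange maps*, Ann. of Math. 115 (1982).
19. B. Weiss, *Dynamics on parameter spaces: submanifold and fractal subset questions*, in *Rigidity in dynamics and geometry*, Springer, 2002.
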